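\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\pphi}{\boldsymbol{\varphi}}
\newcommand{\tA}{\mathbb{A}}
\newcommand{\tB}{\mathbb{B}}
\newcommand{\tM}{\mathbb{M}}
\newcommand{\tN}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sym}{\mathrm{Sym}_0}
\DeclareMathOperator{\dv}{div}
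\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Ill--posedness of the $p$--Stokes system]{Ill--posedness of the $p$--Stokes system below the duality exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady Stokes system for a power--law fluid of index $1<p<d$ in a bounded Lipschitz domain of $\R^d$, $d\ge3$. For forces in $L^m$, the energy method applies when $m\ge m_*=dp/(dp-d+p)$. We prove that, for every $p\ne2$, this is exactly the range in which solutions obtained as limits of approximations are unique: for each $m<m_*$ there is a force in $L^m$, smooth away from one point, that has a continuum of such solutions. For $p<2-2/d$ we also prove that there is no a priori estimate in terms of the $L^1$--norm of the force. In that range, the solutions that correspond to the mollifications of a generic integrable force are unbounded on a set of positive measure. The $L^1$--theory of the $p$--Laplace equation therefore does not extend to power--law fluids.
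\end{abstract}
\maketitle

\section{Introduction.}\label{sec:intro}

This paper deals with slow steady flows of power--law fluids driven by forces that are too singular for the energy method. Let $d\ge3$, let $\Omega\subset\R^d$ be a bounded Lipschitz domain, and let $1<p<d$. Given a force $\ff$, the $p$--Stokes system asks for a velocity $\uu$ and a pressure $\Pi$ such that
\begin{equation}\label{eq:pstokes}
\left\{
\begin{array}{rcll}
-\dv\big(|D\uu|^{p-2}D\uu\big)+\nabla\Pi&=&\ff&\text{ in }\Omega,\\
\dv\uu&=&0&\text{ in }\Omega,\\
\uu&=&\mathbf 0&\text{ on }\partial\Omega,
\end{array}
\right.
\end{equation}
where $D\uu$ is the symmetric part of $\nabla\uu$. The space $L^m(\Omega)$ embeds into the dual of $W_0^{1,p}(\Omega)$ when $m$ is at least the \emph{duality exponent}
\begin{equation}\label{eq:mstar}
m_*:=\frac{dp}{dp-d+p}.
\end{equation}
For such forces, \eqref{eq:pstokes} has a unique solution of finite energy. For $m<m_*$ the customary procedure is to solve the problem for smooth forces $\ff_j\to\ff$ and to pass to the limit. The limits are called approximable solutions, or SOLA. This procedure raises two questions. Do the regularized solutions remain bounded? If they converge, is the limit independent of the regularization?

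For the scalar $p$--Laplace equation with data in $L^1$, both answers are affirmative, by the work of Boccardo and Gallou\"et \cite{BG}, B\'enilan et al.\ \cite{B6}, and Dall'Aglio \cite{Dall}. For $p>2$, uniqueness has recently been extended to all finite measures \cite{DKM}. For the $p$--Laplace system, Dolzmann, Hungerb\"uhler, and M\"uller obtained a priori estimates and existence for measure data \cite{DHM1}, and uniqueness when $p=d$ \cite{DHM2}. Uniqueness for systems with $p<d$ is left open in \cite{KM} and in \cite[Section 1.1]{DKM}. All these works test the equation with truncations of the solution. That tool is unavailable for \eqref{eq:pstokes}, since truncation respects neither the constraint nor the symmetric gradient.

The known results for fluids rely instead on estimates with Muckenhoupt weights. Bul\'{\i}\v{c}ek, Burczak, and Schwarzacher \cite{BBS} proved existence, optimal estimates, and uniqueness for forces as rough as measures, provided that the domain is of class $C^1$ and the fluid is asymptotically Newtonian at high shear rates. They proposed the degenerate power law as a subject for further research. M\^{\i}ndril\u{a} and Schwarzacher \cite{MS} then proved, for $d=3$, a priori estimates and existence for \eqref{eq:pstokes} when $\ff=\dv F$ and the integrability of $F$ is slightly below $p'=p/(p-1)$. This covers $\ff\in L^m(\Omega)$ for $m$ slightly below $m_*$. As far as we know, the question of uniqueness has not been decided for any $m<m_*$ and $p\ne2$. Nor has it been decided whether an a priori estimate for integrable forces holds for all $p$, as it does for the $p$--Laplace system.

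We give negative answers to both questions, in every domain $\Omega$. First, let $p\neq2$ and $m<m_*$. We construct a force $\ff\in L^m(\Omega)$, smooth away from one point, with a continuum of approximable solutions. The regularized forces converge in $L^m(\Omega)$ and the corresponding solutions converge in $W_0^{1,q}(\Omega)$, where $q<p$ can be prescribed (Theorem \ref{thm:nonuniqueness}). Thus \eqref{eq:mstar} is the exact threshold for uniqueness, and uniqueness fails even inside the existence range of \cite{MS}. Second, let $p<2-2/d$, which means $p<4/3$ in three dimensions. We show that the solution operator is unbounded in measure on every open subset of $L^1(\Omega)$, and that regularization by mollifiers diverges for generic integrable forces (Theorem \ref{thm:blowup}).

The first result comes from linearization. When $p\ne2$, rapid oscillations of a background flow produce an arbitrary viscosity contrast in the linearized system. We arrange this contrast so that the linearized system has a solution with a point singularity, which is milder than that of the background and yet has infinite energy. In Sobolev spaces weighted by a power of the distance to the point, we then correct it to a solution of the nonlinear system. The second result comes from a thin jet. If $p<2-2/d$, a force with arbitrarily small $L^1$--norm can pump a unit flux along a segment, and the returning fluid is not confined to a thin set.

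Several earlier counterexamples are related to ours. Spurious solutions of infinite energy go back to Serrin \cite{Serrin}. They were constructed by \v{S}ver\'ak and Yan \cite{SY} for specially designed nonlinear systems, and by Colombo and Tione \cite{CT} for the $p$--Laplace equation. The latter solutions are not approximable, by the scalar theory quoted above. Schikorra \cite{Sch} disproved a Calder\'on--Zygmund estimate for the $p$--Laplace equation with data in divergence form. Our linear example is in the spirit of De Giorgi's \cite{DG}. We also borrow from Milton and Cherkaev \cite{MC} the idea of building a prescribed anisotropic tensor from stiff and soft layers, which we justify with the $H$--convergence technique of Murat and Tartar \cite{MT}.

Section \ref{sec:prelim} fixes the notation and the notion of solution. Section \ref{sec:linear} develops the linear theory of Stokes systems whose coefficients are periodic under a dilation, and Section \ref{sec:background} constructs the background flow. The two main theorems are proved in Sections \ref{sec:nonuniqueness} and \ref{sec:blowup}; the second of these depends only on Section \ref{sec:prelim}. Section \ref{sec:conclusions} summarizes the results and states what they leave open.

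\section{Notation and preliminary facts.}\label{sec:prelim}

\subsection{Notation.}
We always assume that $d\ge3$ and $1<p<d$ and, after a translation, that $0\in\Omega$. We write $B_r=\{|x|<r\}$, $\R^d_*=\R^d\setminus\{0\}$, and $A=B_2\setminus\bar B_1$. A number is \emph{dyadic} if it is an integer power of $2$. The same symbols are used for spaces of scalar, vector, and matrix fields. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the running parameters, and $a\approx b$ if $a\lesssim b\lesssim a$.

Let $\Sym$ be the space of symmetric trace--free matrices, let $\dev$ denote the trace--free part, and put $a\odot b=\frac12(a\otimes b+b\otimes a)$. A \emph{tensor} is a symmetric linear map $\tM$ on $\Sym$. We identify it with the quadratic form $\tM[F]=\tM F:F$ and extend it to all symmetric matrices by $\tM I=0$. For $E,F\in\Sym$ we set
\[
S(E):=|E|^{p-2}E,\qquad \E(E,F):=(S(E)-S(F)):(E-F).
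\]
For $E\ne0$ the derivative $S'(E)$ is a positive definite tensor, which is even and homogeneous of degree $p-2$ in $E$. We recall that (see, e.g., \cite{DE})
\begin{equation}\label{eq:monotone}
\E(E,F)\approx(|E|+|F|)^{p-2}|E-F|^2\approx\big||E|^{\frac{p-2}2}E-|F|^{\frac{p-2}2}F\big|^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:triangle}
\E(E,F)\lesssim\E(E,G)+\E(G,F),\qquad |E|^p\lesssim|F|^p+\E(E,F).
\end{equation}

\subsection{Approximable solutions.}
Let $\VV=\{\vv\in W_0^{1,p}(\Omega):\dv\vv=0\}$. By Korn's inequality and monotonicity, for each $\ff\in W^{-1,p'}(\Omega)$ there is a unique $\uu=\G\ff\in\VV$ with
\[
\int_\Omega S(D\uu):D\pphi=\langle\ff,\pphi\rangle\qquad\forall\,\pphi\in\VV .
\]
The operator $\G:W^{-1,p'}(\Omega)\to\VV$ is continuous, and $\G(t\ff)=t^{1/(p-1)}\G\ff$ for $t>0$.

\begin{definition}[approximable solution]\label{def:sola}
Let $1\le m<\infty$ and $\ff\in L^m(\Omega)$. A field $\uu$ is an $L^m$--approximable solution of \eqref{eq:pstokes} if there are $\ff_j\in C_c^\infty(\Omega)$ and $q\ge\max\{1,p-1\}$ such that $\ff_j\to\ff$ in $L^m(\Omega)$ and $\G\ff_j\to\uu$ in $W_0^{1,q}(\Omega)$.
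\end{definition}

In this situation $S(D\G\ff_j)\to S(D\uu)$ in $L^1(\Omega)$, so $\uu$ is a distributional solution. If $m\ge m_*$, the only $L^m$--approximable solution is $\G\ff$. Since $\G$ is continuous, the definition does not change if the $\ff_j$ are only required to belong to $L^\infty(\Omega)$. Weaker modes of convergence are often allowed in the literature. They enlarge the class of solutions, so our nonuniqueness result applies to them as well.

\subsection{A solenoidal cutoff.}
On a bounded Lipschitz domain $U$, the Bogovski\u{\i} operator $\mathcal B_U$ is a linear right inverse of the divergence on functions of mean zero. It is bounded from $W_0^{k,q}(U)$ to $W_0^{k+1,q}(U)$ for $k\ge0$ and $1<q<\infty$, and it preserves $C_c^\infty(U)$ \cite[Section III.3]{Galdi}.

Fix a smooth radial function $\eta$ that vanishes near $\bar B_1$ and equals one near $\R^d\setminus B_2$. Let $\vv$ be solenoidal in $\R^d_*$, with $|\vv(x)|=o(|x|^{1-d})$ as $x\to0$. Its flux through every sphere $\partial B_r$ vanishes, so we may define
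\[
\CC_1\vv:=\eta\vv-\mathcal B_A(\vv\cdot\nabla\eta),\qquad(\CC_r\vv)(x):=\big(\CC_1[\vv(r\,\cdot)]\big)(x/r).
\]
The field $\CC_r\vv$ is solenoidal in $\R^d$, vanishes in $B_r$, and equals $\vv$ outside $B_{2r}$.

\subsection{Weighted Sobolev spaces.}
For an integer $k\ge0$ and $\mu\in\R$, let $K^k_\mu$ be the Hilbert space of all $y\in H^k_{\rm loc}(\R^d_*)$ such that
\[
\|y\|_{K^k_\mu}^2:=\sum_{r\text{ dyadic}}r^{-2\mu}\|y(r\,\cdot)\|_{H^k(A)}^2\approx\sum_{l=0}^k\int_{\R^d}|x|^{2(l-\mu)-d}|\nabla^ly|^2<\infty .
\]
Functions with compact support in $\R^d_*$ are dense in it. For $k\ge-1$ and $z\in\mathbb C$ we also need the complex spaces
\[
H^k_z:=\{y\in H^k_{\rm loc}(\R^d_*):y(2x)=2^zy(x)\}.
\]
Multiplication by $|x|^{-z}$ identifies $H^k_z$ with $H^k(\Sigma)$, where $\Sigma$ is the closed manifold obtained from $\R^d_*$ by identifying $x$ with $2x$. We equip $H^k_z$ with the corresponding norm. If $\re z<0$, then $H^1_z$ contains no rigid motion other than zero.

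\section{Stokes systems with dilation periodic coefficients.}\label{sec:linear}

A velocity that is homogeneous of degree $\lambda$ has infinite energy at the origin when $\lambda\le\lambda_*:=1-d/p$. Observe that $1-d<\lambda_*<0$. For $\lambda<\lambda_*$ we set
\[
\gamma:=(p-2)(\lambda-1),\qquad z_0:=\tfrac12(2-d-\gamma)=\lambda+\tfrac p2(\lambda_*-\lambda).
\]
In Sections \ref{sec:linear}--\ref{sec:nonuniqueness}, $\lambda$ is any number below $\lambda_*$ and so close to it that
\begin{equation}\label{eq:lambda}
1-d<\lambda<z_0<2z_0-\lambda<0 .
\end{equation}

\subsection{The operator pencil.}
A \emph{coefficient} is a measurable, bounded, uniformly positive definite field of tensors $\tA$ on $\R^d_*$ with $\tA(2x)=\tA(x)$. The expression
\[
\LL_\tA(\vv,\Pi):=\big(-\dv(|x|^\gamma\tA D\vv)+\nabla\Pi,\ \dv\vv\big)
\]
defines bounded operators
\[
\LL_\tA(z):H^1_z\times H^0_{z+\gamma-1}\to H^{-1}_{z+\gamma-2}\times H^0_{z-1}.
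\]
We regard them as operators between fixed spaces on $\Sigma$. Then $\LL_\tA(z)$ is a polynomial in $z$. Since $z$ enters only through terms of lower order, $\LL_\tA(z)-\LL_\tA(z_0)$ is compact.

\begin{lemma}[Fredholm property]\label{lem:fredholm}
If $\re z\ne1-d$, then $\dv:H^1_z\to H^0_{z-1}$ is onto. For every $z$, the operator $\LL_\tA(z)$ is Fredholm of index zero. It is invertible except on a closed discrete set of $z$, which is invariant under translation by $2\pi i/\log2$.
\end{lemma}
\begin{proof}
The field $|x|^{z-1}x$ belongs to $H^1_z$, and the integral of its divergence over $A$ is $|\partial B_1|(2^{z+d-1}-1)\ne0$. It thus suffices to solve $\dv\vv=g$ when $\int_Ag=0$. For this we take $\mathcal B_Ag$ on $A$ and extend it by scaling.

Since $2z_0+\gamma-2=-d$, the target of $\LL_\tA(z_0)$ is the dual of its domain under integration over $A$, and $\LL_\tA(z_0)$ is a saddle point operator. Its principal form $\int_A|x|^\gamma\tA D\vv:D\bar\vv$ is coercive on the solenoidal fields of $H^1_{z_0}$, by Korn's inequality and the absence of rigid motions. The divergence is onto, so $\LL_\tA(z_0)$ is invertible. The analytic Fredholm theorem now applies. The translation invariance holds because the spaces depend only on $2^z$.
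\end{proof}

\begin{definition}[resonant coefficient]
A coefficient $\tA$ is resonant if $\LL_\tA(z)$ has a nontrivial kernel for some $z$ with $\lambda<\re z<z_0$.
\end{definition}

\subsection{Solvability in weighted spaces.}
If $\tA$ is smooth, the interior regularity theory for systems of Stokes type applies \cite{GM}. Namely, if $\LL_\tA(\vv,\Pi)=(\dv G,0)$, then the $H^{k+1}\times H^k$--norm of $(\vv,\Pi)$ on a compact set is controlled by its $H^1\times L^2$--norm and the $H^k$--norm of $G$ on a neighborhood of that set. We combine this with the Floquet transform, as is standard for periodic operators \cite{Kuchment}.

\begin{lemma}[weighted solvability]\label{lem:weighted}
Let $\tA$ be smooth, let $k\ge0$, and let $\LL_\tA(z)$ be invertible whenever $\re z=\mu$. There is a bounded linear map $G\mapsto(\yy,\Pi)$ from $K^k_{\mu+\gamma-1}$ to $K^{k+1}_\mu\times K^k_{\mu+\gamma-1}$ such that $\LL_\tA(\yy,\Pi)=(\dv G,0)$ in $\R^d_*$.
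\end{lemma}
\begin{proof}
By density we may assume that $G$ has compact support in $\R^d_*$. Let $\langle\cdot\rangle$ denote the average over $z=\mu+i\sigma$, $0\le\sigma\le2\pi/\log2$, and put
\[
G_z:=\sum_{r\text{ dyadic}}r^{-(z+\gamma-1)}G(r\,\cdot)\in H^k_{z+\gamma-1}.
\]
Then $\langle G_z\rangle=G$ and, by Parseval's identity, $\langle\|G_z\|_{H^k(A)}^2\rangle=\|G\|^2_{K^k_{\mu+\gamma-1}}$. Let $(\yy_z,\Pi_z)=\LL_\tA(z)^{-1}(\dv G_z,0)$. The inverses are uniformly bounded on the segment, so interior regularity gives
\[
\|\yy_z\|_{H^{k+1}(A)}+\|\Pi_z\|_{H^k(A)}\lesssim\|G_z\|_{H^k(A)} .
\]
The pair $(\yy,\Pi)=(\langle\yy_z\rangle,\langle\Pi_z\rangle)$ solves the system. On $A$, the functions $r^{-\mu}\yy(r\,\cdot)=\langle r^{i\sigma}\yy_z\rangle$ are the Fourier coefficients of $\yy_z$, and the analogous statement holds for $\Pi$. Parseval's identity yields the bound. For real data we take real parts.
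\end{proof}

\subsection{Stability under homogenization.}
Let $\tA_j$ and $\tA$ be coefficients with common upper and lower bounds. We say that $\tA_j$ \emph{$H$--converges} to $\tA$ if the following holds along every subsequence. Whenever $\vv_j\rightharpoonup\vv$ in $H^1_{\rm loc}(\R^d_*)$, $\dv\vv_j=0$, $\Pi_j$ is bounded in $L^2_{\rm loc}$, and $\dv(\tA_jD\vv_j)-\nabla\Pi_j$ is precompact in $H^{-1}_{\rm loc}$, we have $\tA_jD\vv_j\rightharpoonup\tA D\vv$ in $L^2_{\rm loc}$.

Let $\tB(t)$ be a $2\pi$--periodic, measurable, bounded, uniformly positive definite family of tensors, and let $\nu$ be a unit vector. The associated \emph{laminate} is the tensor
\begin{equation}\label{eq:laminate}
\tB^\nu[F]:=\min\Big\{\frac1{2\pi}\int_0^{2\pi}\tB(t)[F+b(t)\odot\nu]\,dt:\ b\in L^2(0,2\pi;\nu^\perp),\ \int_0^{2\pi}b=0\Big\}.
\end{equation}

\begin{lemma}[laminates]\label{lem:laminates}
Let $\tA_j$ and $\tA$ be coefficients with common bounds. Suppose that almost every point has a neighborhood in which either $\tA_j\to\tA$ uniformly, or $\tA=\tB^\nu$ and $\tA_j-\tB(h_jx\cdot\nu)\to0$ uniformly, for some $\tB$, $\nu$, and $h_j\to\infty$. Then $\tA_j$ $H$--converges to $\tA$.
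\end{lemma}
\begin{proof}
Let $T$ be a weak limit of $\tA_jD\vv_j$. It suffices to identify $T$ in each neighborhood. The first case is immediate, and in the second we may assume that $\tA_j=\tB(h_jx\cdot\nu)$.

Fix $F\in\Sym$, let $b$ be the minimizer in \eqref{eq:laminate}, extended periodically, and put $J=\tB(F+b\odot\nu)$. The mean of $J$ is $\tB^\nu F$, and the component of $J\nu$ orthogonal to $\nu$ is constant. Hence $J_j(x):=(J-(\nu\cdot J\nu)I)(h_jx\cdot\nu)$ is divergence free. The fields $\pphi_j=Fx+h_j^{-1}\int_0^{h_jx\cdot\nu}b$ are solenoidal, $\nabla\pphi_j\rightharpoonup F$, and
\[
(\tA_jD\vv_j-\Pi_jI):\nabla\pphi_j=J_j:\nabla\vv_j .
\]
The div--curl lemma \cite{MT}, applied to both sides, gives $T:F=\tB^\nu F:D\vv$.
\end{proof}

\begin{proposition}[persistence of resonance]\label{prop:persistence}
If $\tA_j$ $H$--converges to a resonant coefficient $\tA$, then $\tA_j$ is resonant for all large $j$.
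\end{proposition}
\begin{proof}
Let $\LL_\tA(z_*)$ have a nontrivial kernel, with $\lambda<\re z_*<z_0$. Choose a closed disc $\Delta$ centered at $z_*$ and contained in this strip, with $\LL_\tA(z)$ invertible on $\partial\Delta$. Suppose that, along a subsequence, $\LL_{\tA_j}(z)$ is invertible for all $z\in\Delta$.

\emph{Step 1.} Let $z_j\to z$, let $(\vv_j,\Pi_j)$ be bounded, and let $\LL_{\tA_j}(z_j)(\vv_j,\Pi_j)=(\ff_j,0)$ with $\ff_j\to\ff$ in $H^{-1}(\Sigma)$. Division of the equation by $|x|^\gamma$ produces only additional terms that are bounded in $L^2_{\rm loc}$, so the definition of $H$--convergence applies. Every weak limit $(\vv,\Pi)$ therefore satisfies $\LL_\tA(z)(\vv,\Pi)=(\ff,0)$.

\emph{Step 2.} Fix $\ff\in H^{-1}(\Sigma)$. We claim that $X_j(z):=\LL_{\tA_j}(z)^{-1}(\ff,0)$ is bounded on $\partial\Delta$, uniformly in $j$. Otherwise, normalization gives a sequence as in Step 1 with unit norm, $z\in\partial\Delta$, and $\ff_j\to0$. Its weak limit is zero, so $\vv_j\to0$ in $L^2_{\rm loc}$ and $\Pi_j\to0$ in $H^{-1}_{\rm loc}$. Testing with $\zeta^2\bar\vv_j$, where $\zeta\in C_c^\infty(\R^d_*)$, shows that $D\vv_j\to0$ in $L^2_{\rm loc}$. By Korn's inequality, $\vv_j\to0$ in $H^1_{\rm loc}$. The equation then gives $\nabla\Pi_j\to0$ in $H^{-1}_{\rm loc}$, whence $\Pi_j\to0$ in $L^2_{\rm loc}$. This contradicts the normalization.

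\emph{Step 3.} The functions $X_j$ are holomorphic, so $X_j(z_*)$ is bounded by the maximum principle. By Step 1, the range of $\LL_\tA(z_*)$ contains $(\ff,0)$ for every $\ff$. Lemma \ref{lem:fredholm} implies that $\LL_\tA(z_*)$ is onto, and hence injective. This contradicts the choice of $z_*$.
\end{proof}

\section{A flow with resonant linearization.}\label{sec:background}

We first exhibit a resonant coefficient that is anisotropic. We then replace it by a scalar multiple of a fixed tensor, and finally by the linearization of the power law along a smooth flow.

\subsection{An anisotropic example.}

\begin{lemma}[a homogeneous pair]\label{lem:pair}
Let $\kappa,\hat\kappa\in(1-d,0)$, with $\kappa\ne\hat\kappa$ and $\kappa\ne2-d$. There are a vector field $\ww$ and a symmetric matrix field $T$, smooth in $\R^d_*$ and homogeneous of degrees $\kappa$ and $1-d-\hat\kappa$, such that
\[
\dv\ww=0,\qquad\dv T=0,\qquad T:D\ww>0\qquad\text{in }\R^d_* .
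\]
\end{lemma}
\begin{proof}
Fix a unit vector $e$. Put $r=|x|$, $\omega=x/r$, $c=\omega\cdot e$, $\tau=e-c\omega$, $\ell=\kappa+d-2$, and $\hat\ell=\hat\kappa+d-2$. The field $\ww=r^\kappa((\ell+1)e-\kappa c\,\omega)$ satisfies
\[
D\ww=\kappa r^{\kappa-1}\big(\ell\,\tau\odot\omega+c\,(d\,\omega\otimes\omega-I)\big),
\]
and so it is solenoidal. We look for $T$ in the form
\[
T=r^{-\hat\ell-1}\big(a(c)\,\omega\otimes\omega+2b(c)\,\tau\odot\omega+g(c)\,\tau\otimes\tau+h(c)I\big).
\]
The components of $\dv T$ along $\tau$ and $\omega$ vanish if
\[
h'=(\hat\kappa-1)b-(1-c^2)g'+d\,cg,\qquad
\hat\kappa a=(1-c^2)(b'-g)-(d-1)cb-(\hat\ell+1)h .
\]
We take $b=b_0+b_2c^2$ and $g=g_1c$, and we use these equations to define the odd polynomials $h$ and $a$, of degree at most three. Then $T:D\ww=\kappa P(c)$ on $\partial B_1$, where
\[
P=(d-1)ca+(1-c^2)(\ell b-cg)
\]
is an even polynomial of degree at most four.

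The linear map $(b_0,b_2,g_1)\mapsto P$ is injective. Indeed, let $P=0$. Since $P(0)=\ell b_0$ and $\ell\ne0$, we have $b_0=0$. The conditions $P''(0)=0$ and $P(1)=0$ then read
\begin{align*}
\big(2(d-1)+\hat\kappa\ell\big)b_2+(d-2)(\hat\ell+1)g_1&=0,\\
\big(2(d-1)+\hat\kappa\hat\ell\big)b_2+(d-2)(\hat\ell+1)g_1&=0 .
\end{align*}
As $\hat\kappa(\ell-\hat\ell)\ne0$ and $(d-2)(\hat\ell+1)>0$, we obtain $b_2=g_1=0$. Both spaces have dimension three, so we can choose the parameters such that $P=1/\kappa$.
\end{proof}

Let $\mathcal F$ be the closed convex cone generated by the tensors $F\mapsto(n\cdot Fn)^2$, $|n|=1$. We shall use the S--lemma \cite{PT}: if $E$ and $G$ are symmetric matrices, $E$ has a positive eigenvalue, and $n\cdot Gn\ge0$ whenever $n\cdot En\ge0$, then $G-tE$ is positive semidefinite for some $t\ge0$.

\begin{lemma}[a resonant coefficient]\label{lem:fibers}
There is a continuous resonant coefficient with values in $\mathcal F$.
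\end{lemma}
\begin{proof}
Choose $\kappa\in(\lambda,z_0)\setminus\{2-d\}$ and put $\hat\kappa=2z_0-\kappa$. By \eqref{eq:lambda}, Lemma \ref{lem:pair} applies. For $|x|=1$ let $E=D\ww(x)$ and
\[
\Psi(G):=\int_{|n|=1}e^{(n\cdot En)(n\cdot Gn)}\,dn-T(x):G,\qquad G\in\Sym .
\]
The Hessian of $\Psi$ is positive definite, because a product of nonzero polynomials is nonzero.

We claim that $\Psi(sG)\to\infty$ as $s\to\infty$, for each $G\ne0$. This is clear if $(n\cdot En)(n\cdot Gn)>0$ for some $n$. Otherwise $n\cdot Gn\le0$ on the set $\{n\cdot En>0\}$. This set is dense in $\{n\cdot En\ge0\}$, since the nonzero trace--free matrix $E$ has a positive eigenvalue. By the S--lemma, $-G-tE$ is positive semidefinite for some $t\ge0$. Its trace is zero, so $G=-tE$. Thus $T(x):G<0$, and the claim follows.

Consequently $\Psi$ has a unique minimizer $G(x)$, which is smooth in $x$ by the implicit function theorem. Define
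\[
\tA(x)[F]:=\int_{|n|=1}e^{(n\cdot En)(n\cdot G(x)n)}(n\cdot Fn)^2\,dn,
\]
and extend $\tA$ by homogeneity of degree zero. Its values are positive definite and lie in $\mathcal F$. The equation $\Psi'(G(x))=0$ says that $\tA D\ww=\dev T$ on $\partial B_1$. Since $\gamma+\kappa-1=1-d-\hat\kappa$, we get $|x|^\gamma\tA D\ww=\dev T$ in $\R^d_*$. Hence $(\ww,-\operatorname{tr}T/d)$ belongs to the kernel of $\LL_\tA(\kappa)$.
\end{proof}

\subsection{Reduction to a scalar contrast.}
We call a coefficient \emph{simple} if it is constant on each of finitely many disjoint open sets, its \emph{pieces}, which are contained in $A$ and cover $A$ up to a null set. A modification on a piece is always extended periodically under dilation.

\begin{lemma}[scalar contrast]\label{lem:scalar}
For every positive definite tensor $\tM_0$ there is a simple resonant coefficient of the form $\alpha(x)\tM_0$ with scalar $\alpha$.
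\end{lemma}
\begin{proof}
We call a positive definite tensor $\tM$ \emph{replaceable} if every simple resonant coefficient that equals $\tM$ on a piece $U$ can be modified, on $U$ only, into a simple resonant coefficient whose values on $U$ are multiples of $\tM_0$. Let $\mathcal H$ be the cone of positive definite tensors all of whose positive multiples are replaceable. Clearly $\tM_0\in\mathcal H$.

\emph{Step 1.} The cone $\mathcal H$ is relatively closed among positive definite tensors. Indeed, by Lemma \ref{lem:laminates} and Proposition \ref{prop:persistence}, resonance survives when the value on $U$ is changed to a sufficiently close element of $\mathcal H$, and this element can then be replaced.

Moreover, $\tB^\nu\in\mathcal H$ if $\tB$ is a step function with two values in $\mathcal H$. By the same two results, resonance survives when the value $\tB^\nu$ on $U$ is changed to $\tB(hx\cdot\nu)$ with $h$ large. The new coefficient is simple, and its two new values can be replaced one after the other.

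\emph{Step 2.} Let $\mathcal K$ be the set of positive semidefinite tensors $\tN$ such that $\mathcal H+\tN\subset\mathcal H$. It is a closed convex cone. For a positive semidefinite $\tN$ and a unit vector $\nu$, put
\[
L_\nu:=\{b\odot\nu:b\perp\nu\},\qquad\tN_\nu[F]:=\min_{G\in L_\nu}\tN[F+G].
\]
We claim that $\tN_\nu\in\mathcal K$ if $\tN\in\mathcal H\cup\mathcal K$. First let $\tM,\tN\in\mathcal H$. The laminate of $\tM$ and $\tN/\theta$, with volume fractions $1-\theta$ and $\theta$, is
\[
F\mapsto\min_{G\in L_\nu}\big\{(1-\theta)\tM[F-\theta G]+\tN[F+(1-\theta)G]\big\}.
\]
It belongs to $\mathcal H$ and tends to $\tM+\tN_\nu$ as $\theta\to0$. Thus $\tN_\nu\in\mathcal K$. If instead $\tN\in\mathcal K$, then $\varepsilon\tM_0+\tN\in\mathcal H$, and the tensors $(\varepsilon\tM_0+\tN)_\nu\in\mathcal K$ decrease to $\tN_\nu$ as $\varepsilon\downarrow0$.

\emph{Step 3.} Fix a unit vector $n$. A matrix $E\in\Sym$ is orthogonal to $L_\nu$ if and only if $\nu$ is an eigenvector of $E$. This holds for all $\nu\perp n$ if and only if $E$ is a multiple of $d\,n\otimes n-I$. The hyperplane $\{F\in\Sym:n\cdot Fn=0\}$ is therefore the sum of finitely many spaces $L_\nu$. We apply Step 2 successively with these vectors $\nu$, starting from $\tM_0$. The result is a positive multiple of $F\mapsto(n\cdot Fn)^2$, and it belongs to $\mathcal K$. Hence $\mathcal F\subset\mathcal K$. Every positive definite $\tN\in\mathcal F$ is then the limit of $\varepsilon\tM_0+\tN\in\mathcal H$, and so it belongs to $\mathcal H$.

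\emph{Step 4.} The coefficient of Lemma \ref{lem:fibers} is a uniform limit of simple coefficients with values in $\mathcal F$. By Proposition \ref{prop:persistence}, one of them is resonant. We replace its values one piece at a time.
\end{proof}

\subsection{The background flow.}

\begin{proposition}[resonant flow]\label{prop:background}
Let $p\ne2$. There is a smooth solenoidal field $\bar\uu$ on $\R^d_*$ such that $\bar\uu(2x)=2^\lambda\bar\uu(x)$, $D\bar\uu$ vanishes nowhere, and the coefficient $|x|^{-\gamma}S'(D\bar\uu)$ is resonant.
\end{proposition}
\begin{proof}
Fix unit vectors $\nu$ and $\tilde\nu$ with $0<\nu\cdot\tilde\nu<1$. The quadratic form of $b\odot\nu$ is $(b\cdot x)(\nu\cdot x)$, so unique factorization shows that $L_\nu\cap L_{\tilde\nu}=\{0\}$. Since $d\ge3$, we can choose orthonormal $e_1,e_2\perp\nu$ and put $\beta(t)=e_1\cos t+e_2\sin t$. We define $\tilde\beta\perp\tilde\nu$ in the same way. Let
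\[
\tB(t):=S'(\beta(t)\odot\nu),\qquad\tM_0:=\tB^\nu,
\]
and let $\alpha\tM_0$ be given by Lemma \ref{lem:scalar}. Put $a=\alpha^{1/(p-2)}$.

Choose smooth functions $a_j$ on $A$, with values between $\min a$ and $\max a$, that agree with $a$ on any given compact subset of a piece once $j$ is large. For $j\ge4$, choose nonnegative $\zeta_j\in C_c^\infty(A)$ and $\tilde\zeta_j\in C_c^\infty(B_{1+1/j}\setminus\bar B_{1-1/j})$ whose dyadic dilates together form a partition of unity on $\R^d_*$. With $b\wedge\nu=b\otimes\nu-\nu\otimes b$, define
\begin{gather*}
\yy_j:=h_j^{-2}\dv\Big(|x|^{\lambda-1}\big(a_j\zeta_j\,\beta(h_jx\cdot\nu)\wedge\nu+\tilde\zeta_j\,\tilde\beta(h_jx\cdot\tilde\nu)\wedge\tilde\nu\big)\Big),\\
\uu_j(x):=\sum_{r\text{ dyadic}}r^\lambda\yy_j(x/r).
\end{gather*}
The field $\yy_j$ is the divergence of a skew--symmetric matrix field. Hence $\uu_j$ is smooth and solenoidal, and it has the required scaling. Furthermore,
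\[
|x|^{1-\lambda}D\yy_j=-a_j\zeta_j\,\beta(h_jx\cdot\nu)\odot\nu-\tilde\zeta_j\,\tilde\beta(h_jx\cdot\tilde\nu)\odot\tilde\nu+O(C_j/h_j)
\]
uniformly, with $C_j\ge1$ independent of $h_j\ge1$. We take $h_j=jC_j$.

At each point, at most one dilate of $\zeta_j$ and one dilate of $\tilde\zeta_j$ are nonzero. The two waves take values in $L_\nu$ and $L_{\tilde\nu}$, and $|\beta\odot\nu|=|\tilde\beta\odot\tilde\nu|=2^{-1/2}$. Therefore $|D\uu_j|\approx|x|^{\lambda-1}$ uniformly for large $j$, and the coefficients
\[
\tA_j:=|x|^{-\gamma}S'(D\uu_j)=S'(|x|^{1-\lambda}D\uu_j)
\]
have common bounds. If $U$ is a piece and $r$ is dyadic, then $\tA_j-\alpha\tB(h_jx\cdot\nu/r)\to0$ locally uniformly in $rU$. By Lemma \ref{lem:laminates}, $\tA_j$ $H$--converges to $\alpha\tM_0$. By Proposition \ref{prop:persistence}, we may take $\bar\uu=\uu_j$ with $j$ large.
\end{proof}

\section{Nonuniqueness of approximable solutions.}\label{sec:nonuniqueness}

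Let $p\ne2$ and let $\bar\uu$ be given by Proposition \ref{prop:background}. We define, pointwise in $\R^d_*$,
\begin{equation}\label{eq:force}
\ff:=-\dv S(D\bar\uu).
\end{equation}
This force is smooth in $\R^d_*$ and satisfies $|\ff(x)|\lesssim|x|^{-s-1}$, where
\[
s:=(p-1)(1-\lambda)=1-\lambda-\gamma .
\]
We fix an integer $k>d/2+1$ and a radius $R$ with $\bar\Omega\subset B_R$.

\subsection{A family of singular solutions.}

\begin{proposition}[flows with the same force]\label{prop:family}
There are $\kappa\in(\lambda,z_0)$, $t_0>0$, and real pairs $(\ww_t,\Pi_t)\in H^{k+1}_{\rm loc}(\R^d_*)\times H^k_{\rm loc}(\R^d_*)$, $|t|\le t_0$, with $\dv\ww_t=0$ and the following properties. In $B_R\setminus\{0\}$,
\begin{equation}\label{eq:sameforce}
-\dv S(D\bar\uu+D\ww_t)+\nabla\Pi_t=\ff .
\end{equation}
For dyadic $r\le2R$,
\begin{equation}\label{eq:growth}
\|\ww_t(r\,\cdot)\|_{H^{k+1}(A)}\lesssim r^\kappa,\qquad\|\Pi_t(r\,\cdot)\|_{H^k(A)}\lesssim r^{\kappa+\gamma-1}.
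\end{equation}
For $t\ne t'$,
\begin{equation}\label{eq:infinite}
\int_\Omega\E(D\bar\uu+D\ww_t,D\bar\uu+D\ww_{t'})=\infty .
\end{equation}
\end{proposition}
\begin{proof}
Let $\tA=|x|^{-\gamma}S'(D\bar\uu)$.

\emph{Step 1.} Take a nonzero element $(\vv,\Pi)$ of the kernel of $\LL_\tA(z)$, where $z=\kappa+i\sigma$ and $\lambda<\kappa<z_0$. It is smooth by interior regularity. Moreover $D\vv\not\equiv0$. Otherwise $\vv=0$ and $\Pi$ is constant, and then $\Pi=0$ because $\kappa+\gamma-1<1-d-z_0<0$. After multiplication by a constant, we may assume that $\ww:=\re\vv$ satisfies $D\ww\not\equiv0$ on $A$. There is a sequence of dyadic $r\to0$ along which $r^{i\sigma}\to1$. Along this sequence,
\begin{equation}\label{eq:lower}
\|(D\ww)(r\,\cdot)\|_{L^2(A)}\gtrsim r^{\kappa-1}.
\end{equation}

\emph{Step 2.} By Lemma \ref{lem:fredholm} we can choose $\mu\in(\kappa,2\kappa-\lambda)$ to which Lemma \ref{lem:weighted} applies. Let $\chi\in C_c^\infty(B_{2R})$ equal one on $B_R$, and put
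\[
Q(x,F):=S(D\bar\uu(x)+F)-S(D\bar\uu(x))-S'(D\bar\uu(x))F .
\]
For dyadic $r$ we have $Q(rx,r^{\lambda-1}F)=r^{\lambda+\gamma-1}Q(x,F)$. Since $D\bar\uu$ does not vanish, $Q$ is smooth near $\bar A\times\{0\}$, and it vanishes to second order at $F=0$. As $k>d/2$, all sufficiently small $F_1,F_2\in H^k(A)$ with values in $\Sym$ satisfy
\[
\|Q(\cdot,F_1)-Q(\cdot,F_2)\|_{H^k(A)}\lesssim\big(\|F_1\|_{H^k(A)}+\|F_2\|_{H^k(A)}\big)\|F_1-F_2\|_{H^k(A)} .
\]

For solenoidal $\yy$ with $\|\yy\|_{K^{k+1}_\mu}\le|t|$, let $G(\yy):=\chi\,Q(\cdot,tD\ww+D\yy)$. Since $\mu>\kappa$, for dyadic $r\le2R$ we have
\[
\|r^{1-\lambda}(tD\ww+D\yy)(r\,\cdot)\|_{H^k(A)}\lesssim|t|\,r^{\kappa-\lambda}.
\]
For small $|t|$ it follows that
\begin{align*}
r^{1-\mu-\gamma}\|G(\yy)(r\,\cdot)\|_{H^k(A)}&\lesssim t^2r^{2\kappa-\lambda-\mu},\\
r^{1-\mu-\gamma}\|(G(\yy_1)-G(\yy_2))(r\,\cdot)\|_{H^k(A)}&\lesssim|t|\,r^{\kappa-\lambda}r^{-\mu}\|(\yy_1-\yy_2)(r\,\cdot)\|_{H^{k+1}(A)} .
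\end{align*}
The exponents $2\kappa-\lambda-\mu$ and $\kappa-\lambda$ are positive. Thus $G$ takes values of norm $O(t^2)$ in $K^k_{\mu+\gamma-1}$, and its Lipschitz constant is $O(|t|)$. For small $|t|$, Lemma \ref{lem:weighted} and the contraction principle give $(\yy_t,\hat\Pi_t)\in K^{k+1}_\mu\times K^k_{\mu+\gamma-1}$ with
\[
\LL_\tA(\yy_t,\hat\Pi_t)=(\dv G(\yy_t),0).
\]
The pair $\ww_t=t\ww+\yy_t$, $\Pi_t=t\re\Pi+\hat\Pi_t$ satisfies \eqref{eq:sameforce} and \eqref{eq:growth}.

\emph{Step 3.} Near the origin $|D\ww_t|\le\frac12|D\bar\uu|$, because $\kappa>\lambda$. By \eqref{eq:monotone}, the integrand in \eqref{eq:infinite} is comparable there to $|x|^\gamma|D\ww_t-D\ww_{t'}|^2$. We also have $|D\yy_t|\lesssim|x|^{\mu-1}$ with $\mu>\kappa$. Hence, for the small radii in \eqref{eq:lower}, the integral over $rA$ is at least a constant times
\[
|t-t'|^2r^{\gamma+2\kappa-2+d}=|t-t'|^2r^{2(\kappa-z_0)},
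\]
which tends to infinity.
\end{proof}

\subsection{The main result.}
It remains to impose the boundary condition and to show that each of these singularities is selected by some regularization of the force.

\begin{theorem}[nonuniqueness]\label{thm:nonuniqueness}
Let $d\ge3$, $1<p<d$, $p\ne2$, $1\le m<m_*$, and $\max\{1,p-1\}<q<p$. There is a force $\ff\in L^m(\Omega)\cap C^\infty(\bar\Omega\setminus\{0\})$ for which \eqref{eq:pstokes} has a family $\{\uu^t\}_{|t|\le t_0}$, $t_0>0$, of pairwise distinct $L^m$--approximable solutions. For each of them, the convergence in Definition \ref{def:sola} takes place in $W_0^{1,q}(\Omega)$.
\end{theorem}
\begin{proof}
At $\lambda=\lambda_*$ we have $s+1=d/m_*$ and $1-\lambda=d/p$. We can therefore choose $\lambda<\lambda_*$ such that \eqref{eq:lambda} holds and
\begin{equation}\label{eq:choice}
m(s+1)<d,\qquad q(1-\lambda)<d .
\end{equation}
The force \eqref{eq:force} then belongs to $L^m(\Omega)$. We fix $|t|\le t_0$ and put $\vv=\bar\uu+\ww_t$.

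\emph{Step 1.} We regularize the force. For $F\in\Sym$, consider the smooth solenoidal field
\[
\hat\uu:=\CC_{1/8}\bar\uu+Fx-\CC_{1/2}(Fx),
\]
which equals $\bar\uu$ outside $B_1$. If $F$ is small, then $D\hat\uu\ne0$ outside $B_{1/2}$. In $\bar B_{1/2}$ we have $D\hat\uu=D\CC_{1/8}\bar\uu+F$. Since $\dim\Sym>d$, the image of the smooth map $D\CC_{1/8}\bar\uu$ is a null set. We can thus choose $F$ such that $D\hat\uu$ vanishes nowhere in $\R^d$.

With $r_j=2^{-j}$, define
\[
\vv_j:=r_j^\lambda\hat\uu(\cdot/r_j)+\CC_{r_j}\ww_t,\qquad\ff_j:=-\dv S(D\vv_j)+\nabla\big(\eta(\cdot/r_j)\Pi_t\big).
\]
The field $\vv_j$ is solenoidal and of class $C^2$. In $\Omega\setminus B_{2r_j}$ we have $\vv_j=\vv$ and $\ff_j=\ff$. In $B_{2r_j}$, the bounds \eqref{eq:growth} and the inequality $\kappa>\lambda$ give, for large $j$,
\[
|D\vv_j|\approx r_j^{\lambda-1},\qquad|\nabla^2\vv_j|\lesssim r_j^{\lambda-2},\qquad|\ff_j|\lesssim r_j^{-s-1}.
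\]
Hence $\ff_j\in L^\infty(\Omega)$ and, by \eqref{eq:choice}, $\ff_j\to\ff$ in $L^m(\Omega)$. Moreover, $|D\vv_j|\lesssim|x|^{\lambda-1}$ in $\Omega$, uniformly in $j$.

\emph{Step 2.} Let $\uu_j=\G\ff_j$. We show that
\begin{equation}\label{eq:relative}
I_j:=\int_\Omega\E(D\uu_j,D\vv_j)\lesssim1 .
\end{equation}
By the definition of $\ff_j$, we have $\int_\Omega(S(D\uu_j)-S(D\vv_j)):D\pphi=0$ for all $\pphi\in\VV$. Fix $\delta>0$ with $\bar B_{2\delta}\subset\Omega$. For $2r_j<\delta$, the field $\pphi=\uu_j-\vv_j+\CC_\delta\vv$ belongs to $\VV$. Since $\CC_\delta\vv$ vanishes in $B_\delta$, we obtain from \eqref{eq:triangle} that
\[
I_j=\int_\Omega(S(D\vv_j)-S(D\uu_j)):D\CC_\delta\vv\lesssim1+\|D\uu_j\|_{L^p(\Omega\setminus B_\delta)}^{p-1}\lesssim1+I_j^{1/p'} .
\]
This proves \eqref{eq:relative}.

\emph{Step 3.} We pass to the limit. By \eqref{eq:triangle},
\[
|D\uu_j|\lesssim|x|^{\lambda-1}+\E(D\uu_j,D\vv_j)^{1/p}.
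\]
In view of \eqref{eq:choice}, \eqref{eq:relative}, and Korn's inequality, $\uu_j$ is bounded in $W^{1,p}_{\rm loc}(\Omega\setminus\{0\})$ and in $W_0^{1,\tilde q}(\Omega)$ for some $\tilde q>q$. A subsequence converges weakly in these spaces to a field $\uu^t$.

Let $B\Subset\Omega\setminus\{0\}$ be a ball and let $0\le\zeta\in C_c^\infty(B)$. We test the equation for $\uu_j$ with
\[
\zeta(\uu_j-\uu^t)-\mathcal B_B\big(\nabla\zeta\cdot(\uu_j-\uu^t)\big).
\]
By Rellich's theorem $\uu_j\to\uu^t$ in $L^p(B)$, so the second term tends to zero in $W^{1,p}(B)$. Since $\ff_j=\ff$ on $B$ for large $j$, we obtain $\int\zeta\,\E(D\uu_j,D\uu^t)\to0$. Thus $D\uu_j\to D\uu^t$ in measure, and hence in $L^q(\Omega)$. By Korn's inequality, $\uu_j\to\uu^t$ in $W_0^{1,q}(\Omega)$. Therefore $\uu^t$ is an $L^m$--approximable solution.

\emph{Step 4.} Fatou's lemma and \eqref{eq:relative} give $\int_\Omega\E(D\uu^t,D\bar\uu+D\ww_t)<\infty$ for each $t$. If $\uu^t=\uu^{t'}$ for some $t\ne t'$, then \eqref{eq:triangle} contradicts \eqref{eq:infinite}.
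\end{proof}

\begin{corollary}[the exact threshold]
Let $d\ge3$, $1<p<d$, $p\ne2$, and $1\le m<\infty$. The following statements are equivalent.
\begin{enumerate}
\item Every $\ff\in L^m(\Omega)$ has at most one $L^m$--approximable solution.
\item The restriction of $\G$ to $C_c^\infty(\Omega)$ extends continuously from $L^m(\Omega)$ into the measurable fields, endowed with convergence in measure.
\item $m\ge m_*$.
\end{enumerate}
\end{corollary}
\begin{proof}
The Sobolev embedding shows that (3) implies (2), and (2) clearly implies (1). By Theorem \ref{thm:nonuniqueness}, (1) implies (3).
\end{proof}

\section{Failure of a priori estimates for integrable forces.}\label{sec:blowup}

In this section $1<p<2-2/d$, so that
\[
b:=d(p-1)<d-2 .
\]
A jet of radius $\varepsilon$ and unit flux has strain of order $\varepsilon^{-d}$ and stress of order $\varepsilon^{-b}$. The force that sustains it should therefore have $L^1$--norm of order $\varepsilon^{d-2-b}$. To justify this we must differentiate the stress across the zeros of the strain.

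\subsection{The variation of the stress.}
The next estimate is a variant of a lemma of Colombini, Jannelli, and Spagnolo \cite{CJS}. We include a short proof.

\begin{lemma}[bounded variation]\label{lem:bv}
Let $k>1/(p-1)$ be an integer and let $E\in C^k([0,1]^d;\Sym)$. The total variation of $S(E)$ in $(0,1)^d$ is at most $C(d,p,k)\|E\|_{C^k}^{p-1}$.
\end{lemma}
\begin{proof}
We may assume that $\|E\|_{C^k}=1$. Since $p<2$, for $\delta>0$ we have, almost everywhere,
\[
\big|\partial_l\big((\delta+|E|^2)^{\frac{p-2}2}E\big)\big|\lesssim\sum_{i,j:\,E_{ij}\ne0}|E_{ij}|^{p-2}|\partial_lE_{ij}| .
\]
By Fubini's theorem and the lower semicontinuity of the variation, it suffices to bound $\int_{\{g\ne0\}}|g|^{p-2}|g'|$ for scalar functions with $\|g\|_{C^k([0,1])}\le1$.

Given $0<h\le1$, divide $[0,1]$ into at most $2h^{-1/k}$ intervals of length at most $h^{1/k}$. On each of them, a Taylor polynomial $P$ of degree $k-1$ satisfies $|g-P|\le h$ and $\int|g'-P'|\le h$. Since $P$ has at most $k$ intervals of monotonicity, on that interval we have
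\[
\int_{\{|g|\le h\}}|g'|\le\int_{\{|P|\le2h\}}|P'|+h\le(4k+1)h .
\]
Summation gives $\int_{\{|g|\le h\}}|g'|\lesssim h^{1-1/k}$ on $[0,1]$. Decomposing into the sets $\{2^{-n-1}<|g|\le2^{-n}\}$, we bound the desired integral by a multiple of $\sum_{n\ge0}2^{-n(p-1-1/k)}<\infty$.
\end{proof}

\subsection{Unboundedness of the solution operator.}
Let $\rho\in C_c^\infty(B_1)$ be a nonnegative radial mollifier and put $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$. Forces are extended by zero before they are mollified.

\begin{theorem}[no a priori estimate in $L^1$]\label{thm:blowup}
Let $d\ge3$ and $1<p<2-2/d$. There is $c_0>0$ with the following properties.
\begin{enumerate}
\item For every $n$, the forces $\ff\in C_c^\infty(\Omega)$ with $\big|\{|\G\ff|>n\}\big|>c_0$ are dense in $L^1(\Omega)$.
\item For every $\ff$ in a dense $G_\delta$--subset of $L^1(\Omega)$,
\[
\limsup_{j\to\infty}|\G(\rho_{1/j}*\ff)(x)|=\infty
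\]
on a set of measure at least $c_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first construct the jet and its stress, and then compare the jet with the exact solution. Throughout, $\varepsilon$ is small.

\emph{Step 1.} We define the velocity. Let $e$ be a unit vector, let $\bar B_{3\ell}\subset\Omega$, and put $x_\pm=\pm\ell e$. Let $\Gamma$ be the segment that joins these points and $\Gamma_\varepsilon$ its $\varepsilon$--neighborhood. The source flow $\kk(x)=x/(|\partial B_1||x|^d)$ satisfies $\dv\kk=\delta_0$. We multiply $\pm\kk(\cdot-x_\pm)$ by cutoff functions with disjoint supports in $B_{2\ell}$, and we correct their sum with the Bogovski\u{\i} operator of $B_{3\ell}$ minus two small balls around $x_\pm$. This gives a field $\hh$ with compact support in $\Omega$, smooth away from $x_\pm$, such that
\[
\dv\hh=\delta_{x_+}-\delta_{x_-},\qquad\hh=\pm\kk(\cdot-x_\pm)\ \text{ near }x_\pm .
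\]
If $\delta_\Gamma$ denotes arc length on $\Gamma$, then $\dv(e\,\delta_\Gamma)=\delta_{x_-}-\delta_{x_+}$. Hence
\[
\vv_\varepsilon:=\rho_\varepsilon*(\hh+e\,\delta_\Gamma)
\]
belongs to $\VV\cap C_c^\infty(\Omega)$, and $|\nabla^l\vv_\varepsilon|\le C_l\,\varepsilon^{1-d-l}$ for all $l$. Outside $\Gamma_\varepsilon$ we have $\vv_\varepsilon=\rho_\varepsilon*\hh$. There it coincides with $\hh$ in fixed neighborhoods of $x_\pm$, because $\kk$ is harmonic, and it converges to $\hh$ in $C^1$ away from $x_\pm$.

We cover $\Gamma_{3\varepsilon}$ by $O(\varepsilon^{-1})$ open cubes of side $\varepsilon$. Lemma \ref{lem:bv} and scaling show that the total variation of $S(D\vv_\varepsilon)$ satisfies
\begin{equation}\label{eq:variation}
|\nabla S(D\vv_\varepsilon)|(\Gamma_{3\varepsilon})\lesssim\varepsilon^{-1}\varepsilon^{d-1}\varepsilon^{-b}=\varepsilon^{d-2-b}=:\theta^2 .
\end{equation}
Note that $\theta\to0$ as $\varepsilon\to0$.

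\emph{Step 2.} We define the force. The matrix $S(D\kk)$ is a multiple of $|x|^{-b}(I-d\,x\otimes x/|x|^2)$. Its divergence is a multiple of $\nabla|x|^{-b}$, so $S(D\kk)-c_1|x|^{-b}I$ is divergence free in $\R^d_*$ for a suitable constant $c_1$. Also, every smooth compactly supported vector field is the divergence of a smooth bounded diagonal matrix field, obtained by integrating its $i$th component in $x_i$. We cut off the stresses of the source and of the sink and correct their divergence in this way. We obtain a symmetric matrix field $T$, smooth and divergence free away from $x_\pm$, such that
\begin{equation}\label{eq:stress}
|T|\lesssim\varepsilon^{-b},\qquad|\dev T-S(D\vv_\varepsilon)|\lesssim1\qquad\text{outside }\Gamma_\varepsilon .
\end{equation}

Let $\ff_0\in C_c^\infty(\Omega)$, and write $\ff_0=-\dv F_0$ with $F_0$ smooth, bounded, and diagonal. Take $\zeta_\varepsilon\in C_c^\infty(\Gamma_{3\varepsilon})$ with $0\le\zeta_\varepsilon\le1$, $\zeta_\varepsilon=1$ on $\Gamma_{2\varepsilon}$, and $|\nabla\zeta_\varepsilon|\lesssim\varepsilon^{-1}$. Define
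\[
T_\varepsilon:=\zeta_\varepsilon S(D\vv_\varepsilon)+(1-\zeta_\varepsilon)(T+\theta F_0),\qquad\ff_\varepsilon:=-\dv T_\varepsilon\in W^{-1,p'}(\Omega).
\]
Then
\[
\ff_\varepsilon-\theta\ff_0=-\theta\zeta_\varepsilon\ff_0-\zeta_\varepsilon\dv S(D\vv_\varepsilon)-\big(S(D\vv_\varepsilon)-T-\theta F_0\big)\nabla\zeta_\varepsilon .
\]
By \eqref{eq:variation}, \eqref{eq:stress}, and $|\Gamma_{3\varepsilon}|\lesssim\varepsilon^{d-1}$, the distribution $\ff_\varepsilon$ is a measure with compact support in $\Omega$, and
\begin{equation}\label{eq:cheap}
|\theta^{-1}\ff_\varepsilon-\ff_0|(\Omega)\lesssim\theta .
\end{equation}

\emph{Step 3.} We compare $\uu_\varepsilon=\G\ff_\varepsilon$ with $\vv_\varepsilon$. Let $\varepsilon$ be so small that $\theta|F_0|\le1$. Testing with $\uu_\varepsilon-\vv_\varepsilon$ and using \eqref{eq:stress}, we find
\[
\int_\Omega\E(D\uu_\varepsilon,D\vv_\varepsilon)=\int_\Omega(T_\varepsilon-S(D\vv_\varepsilon)):(D\uu_\varepsilon-D\vv_\varepsilon)\le C\int_{\Omega\setminus\Gamma_\varepsilon}|D\uu_\varepsilon-D\vv_\varepsilon|,
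\]
with $C$ independent of $\varepsilon$ and $\ff_0$. If $t=|E-F|$, then \eqref{eq:monotone} gives $\E(E,F)\gtrsim t^2/(|F|^{2-p}+t^{2-p})$. Distinguishing whether or not $t$ exceeds a large multiple of $1+|F|^{2-p}$, we obtain
\[
C|E-F|\le\tfrac12\E(E,F)+C'(1+|F|^{2-p}).
\]
Outside $\Gamma_\varepsilon$ we have $|D\vv_\varepsilon|\lesssim1+|D\hh|$, and $|D\hh|^{2-p}$ is integrable because $d(2-p)<d$. Consequently,
\begin{equation}\label{eq:close}
\int_\Omega\E(D\uu_\varepsilon,D\vv_\varepsilon)\le C_0,
\end{equation}
with $C_0$ independent of $\varepsilon$ and $\ff_0$.

\emph{Step 4.} We claim that there is $c_0>0$ such that, for all small $\varepsilon$, every $\ww\in\VV$ with $\int_\Omega\E(D\ww,D\vv_\varepsilon)\le C_0$ satisfies $|\{|\ww|>c_0\}|>c_0$. Otherwise there are $\varepsilon_j\to0$ and corresponding fields $\ww_j$ that tend to zero in measure. On a ball $B\Subset\Omega\setminus\Gamma$, the sequence $D\ww_j$ is bounded in $L^p(B)$ by \eqref{eq:triangle}. By Korn's inequality, $\ww_j$ is bounded in $W^{1,p}(B)$ up to rigid motions, and these are bounded because $\ww_j\to0$ in measure. Thus $D\ww_j\rightharpoonup0$ in $L^p_{\rm loc}(\Omega\setminus\Gamma)$. Young's inequality gives
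\[
\E(E,F)\ge\tfrac1{p'}|F|^p-S(F):E .
\]
We take $E=D\ww_j$ and $F=D\vv_{\varepsilon_j}$, integrate over a compact set $K\subset\Omega\setminus\Gamma$, and let $j\to\infty$. This yields $\int_K|D\hh|^p\le p'C_0$ for every such $K$, which is impossible since $|D\hh|\approx|x-x_+|^{-d}$ near $x_+$.

\emph{Step 5.} By \eqref{eq:close} and Step 4, the field $\G(\theta^{-1}\ff_\varepsilon)=\theta^{-1/(p-1)}\uu_\varepsilon$ exceeds $n$ in modulus on a set of measure greater than $c_0$, provided that $\varepsilon$ is small. This condition defines an open subset of $W^{-1,p'}(\Omega)$. It therefore also holds for the smooth force $\theta^{-1}\rho_\delta*\ff_\varepsilon$ when $\delta$ is small. By \eqref{eq:cheap}, this force can be made arbitrarily close to $\ff_0$ in $L^1(\Omega)$. Since $\ff_0\in C_c^\infty(\Omega)$ was arbitrary, (1) follows.

Finally, let $O_n$ be the set of all $\ff\in L^1(\Omega)$ such that $|\{|\G(\rho_{1/j}*\ff)|>n\}|>c_0$ for some $j\ge n$. This set is open. It contains the forces in (1), and so it is dense. By Baire's theorem, $\bigcap_nO_n$ is a dense $G_\delta$--set. For $\ff$ in this intersection, the sets $\{\sup_{j\ge n}|\G(\rho_{1/j}*\ff)|>n\}$ decrease with $n$ and have measure greater than $c_0$. Their intersection has measure at least $c_0$, which proves (2).
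\end{proof}

\section{Conclusions.}\label{sec:conclusions}

For $d\ge3$ and $1<p<d$, the results above lead to the following picture.

\begin{itemize}
\item For every $p\ne2$, the duality exponent $m_*$ is the exact threshold for the uniqueness of approximable solutions. In three dimensions, $m_*=3p/(4p-3)$. Below it, a single point singularity of the force is enough to destroy uniqueness.

\item The singularity is interior, so smoothness of $\partial\Omega$ does not help. In particular, the uniqueness theory of \cite{BBS} for asymptotically Newtonian fluids does not extend to power laws, however close $p$ is to $2$.

\item For $p<2-2/d$, there is no a priori estimate for integrable forces, and hence none for measures. Theorem \ref{thm:blowup} shows that mollification generically diverges. It does not exclude that specially chosen regularizations converge.

\item We do not decide whether an a priori estimate for integrable forces holds throughout the range $2-2/d\le p<d$. The planar case is not covered, since both constructions use $d\ge3$.
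\end{itemize}

\end{document}
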